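\documentclass[12pt,a4paper]{article}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newenvironment{proof}[1][Proof]{\noindent\textbf{#1.} }{\hfill $\Box$\medskip}

\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\E}{\mathbf{E}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\XX}{\mathcal{X}}
\newcommand{\VV}{\mathcal{V}}
\newcommand{\rk}{\operatorname{rk}}

\begin{document}

\title{Entire curves in generic hypersurfaces of degree at least 26 in $\PP^4$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
On a generic hypersurface of degree $d\geq 26$ in $\PP^4_\C$, each entire curve lies in a section by a quartic. For $d\geq 32$ a generic hypersurface is Kobayashi hyperbolic. Both statements hold on a Zariski open set of hypersurfaces.
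\begin{center}\textbf{R\'esum\'e}\end{center}
Sur une hypersurface g\'en\'erique de degr\'e $d\geq 26$ de $\PP^4_\C$, chaque courbe enti\`ere est contenue dans une quartique. Pour $d\geq 32$, une hypersurface g\'en\'erique est hyperbolique.
\end{abstract}

\section{Introduction}

Kobayashi's conjecture \cite{Ko} predicts that a generic hypersurface of degree $d\geq 7$ in $\PP^4$ contains no entire curve, that is, no nonconstant holomorphic image of $\C$. The Green--Griffiths conjecture \cite{GG} predicts that entire curves are algebraically degenerate as soon as $d\geq 6$. Rousseau \cite{Ro} proved degeneracy for generic hypersurfaces of degree $d\geq 593$, and Diverio and Trapani \cite{DT} deduced hyperbolicity for very generic hypersurfaces in the same range. The results valid in all dimensions \cite{DMR,Brot,BK} require larger degrees in $\PP^4$.

Guo, Hou and Xie have recently settled both conjectures for surfaces \cite{GHX1}. They have also proved hyperbolicity in the optimal range, in high dimension, outside a set of hypersurfaces of measure zero \cite{GHX2}. A set of measure zero can be Zariski dense, and to our knowledge $593$ has remained the best bound for generic hypersurfaces of $\PP^4$.

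Below, \emph{generic} means outside a proper algebraic subset, and \emph{very generic} means outside a countable union of such subsets. Our results are the following.

\begin{theorem}\label{A}
Let $X\subset\PP^4$ be a generic hypersurface of degree $d\geq 26$. Then every entire curve $f:\C\to X$ is algebraically degenerate. More precisely, it lies in a hypersurface of degree at most $4$.
\end{theorem}

\begin{theorem}\label{B}
A generic hypersurface of degree $d\geq 32$ in $\PP^4$ is Kobayashi hyperbolic.
\end{theorem}

The two theorems are independent of \cite{GHX1,GHX2}. Combining the first with \cite{GHX1} gives:

\begin{corollary}\label{cor}
A very generic hypersurface of degree $d\geq 26$ in $\PP^4$ is Kobayashi hyperbolic.
\end{corollary}

This falls short of the conjectures: we obtain nothing for $6\leq d\leq 25$.

As in \cite{Ro}, there are two ingredients. Section 2 concerns vector fields on the vertical jet space of the universal hypersurface, a method due to Clemens, Ein and Voisin \cite{Cl,Ein,Vo} and extended to jets by Siu and P\u{a}un \cite{Siu,Pa}. The known frames have pole order $12$ on $3$-jets \cite{Ro} and $5k-2$ on $k$-jets \cite{Dar}. We construct vector fields only along the jets of entire curves, from auxiliary forms given by a version of Siegel's lemma. On $64$-jets the cost is then $5/2$ for each differentiation, plus $1/8$ of the weight of the jet differential. Degrees are defined through Nevanlinna theory, in the manner of \cite{McQ} and \cite{GVF}. The slopes of filtered sheaves are inspired by \cite{FW}.

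Section 3 counts Green--Griffiths jet differentials. The lower bound comes from Riemann--Roch and from Demailly's probabilistic use of the Morse inequalities \cite{De85,De11}. The upper bound comes from the vanishing found in Section 2. To get it we restrict to a surface and, as in \cite{DT}, divide by the equation of that surface.

Section 4 checks that the two bounds are incompatible.

\section{Vector fields}

Put $S_e=H^0(\PP^4,\OO(e))$ and $N_e=\dim S_e$, so that $N_e=0$ for $e<0$. Let $U\subset S_d$ be the affine open set of forms $F$ defining a smooth hypersurface $X_F$, and let $\XX\subset\PP^4\times U$ be the universal hypersurface. Let $J_k$ be the smooth variety of pairs $(F,\gamma)$, where $\gamma(\tau)$ is a $k$-jet of a curve in $X_F$. We pull back bundles to $J_k$ through $\gamma(0)$ without changing their names, and $T_X$ denotes the relative tangent bundle of $\XX$.

Let $E_{k,m}$ be the relative Green--Griffiths bundle. Thus $H^0(\XX,E_{k,m}(-t))$ is the space of sections of $\OO(-t)$ on $J_k$ that have weight $m$ under rescaling of $\tau$.

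We shall use two classical facts. By Lefschetz, every surface in $X_F$ is cut out by one form. By Ein \cite{Ein}, every subvariety of a very generic hypersurface of degree $d\geq 9$ in $\PP^4$ is of general type.

The two theorems are proved together, with the following constants.
\[
\begin{array}{l|ccccc}
 & n & d_0 & k & \lambda & \rho\\ \hline
\text{Theorem \ref{A}} & 5 & 26 & 64 & 5/2 & 1/8\\
\text{Theorem \ref{B}} & 1 & 32 & 48 & 3 & 5/24
\end{array}
\]
Fix $d\geq d_0$. We shall derive a contradiction from the following assumption.

\begin{quote}
$(*)$ For a Zariski dense set of $F\in U$, the hypersurface $X_F$ contains an entire curve $f$ lying on no hypersurface of degree $<n$.
\end{quote}

Replacing $f$ by $f\circ\exp$, we may take $f$ transcendental. Its characteristic function then satisfies $\log r=o(T_f(r))$. On the set of these pairs $(F,f)$, choose an ultrafilter such that, for each proper algebraic subset of $U$, almost every pair has $F$ outside that subset. ``Almost every curve'' will refer to this ultrafilter.

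\begin{lemma}\label{nondeg}
(i) For each $b$, almost every curve lies on no algebraic curve of degree $\leq b$.

(ii) For $e<d$ there is a subspace $V_e\subset S_e$ of dimension $v_e=N_e-N_{e-n}$ whose restriction to almost every curve is injective.
\end{lemma}

\begin{proof}
An irreducible algebraic curve containing $f(\C)$ has geometric genus at most $1$. The $F$ for which $X_F$ contains such a curve of degree $\leq b$ form a constructible set. By Ein's theorem it is not dense, which gives (i).

Let $I\subset S_e$ be the space of forms vanishing on $f$. Let $\Gamma\supset f(\C)$ be a component of their common zero set in $X_F$. If $\Gamma$ is a curve, its degree is at most $de^2$, and (i) excludes this almost always. Otherwise $I=0$, or $\Gamma$ is a surface cut out by a form of degree $\geq n$ that divides every element of $I$. Hence $\dim I\leq N_{e-n}$, and some $v_e$ monomials are independent on $f$. There are finitely many sets of monomials, so one set serves for almost every curve.
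\end{proof}

Consider families of meromorphic functions on $\C$ indexed by our curves, modulo equality for almost every curve. They form a field with a derivation $g\mapsto g'$. Let $\K$ be the subfield generated over $\C$ by the coefficients of $F$, the affine coordinates of $f$ and all their derivatives. The series $\gamma(\tau)=\sum f^{(j)}\tau^j/j!$ defines a $\K$-point of $J_k$. Its Zariski closure $Z\subset J_k$ is irreducible and dominates $U$.

A \emph{model} is a smooth projective variety $Y$ with $\C(Y)\subset\K$. A property holds on \emph{large} models if it holds on all those that dominate some fixed model. Almost every curve induces a map $f_Y:\C\to Y$, whose image is not contained in any prescribed proper subvariety. For a line bundle $L$ on $Y$ put
\[
\deg L=\lim_{(F,f)}\ \lim_r\ \frac{T_L(f_Y,r)}{T_f(r)} .
\]
The inner limit is taken along an ultrafilter on $[1,\infty)$ containing the complement of every set of finite measure. The limit is finite: by the lemma on the logarithmic derivative, each $g\in\K$ satisfies $T(g,r)\leq (C+o(1))T_f(r)$, with $C$ independent of the curve.

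The degree is additive and compatible with pull-back, and $\deg\OO(1)=1$ when $Y$ maps to $\PP^4$. By the first main theorem it is nonnegative on effective divisors. It is therefore given by a movable curve class on $Y$. For such a class, torsion-free sheaves have Harder--Narasimhan filtrations, and $\mu_{\min}$ is additive on tensor products modulo torsion \cite{GKP}. The inequality $\mu_{\min}(A)\geq c$ says that $\deg R\geq c\rk R$ for every coherent quotient $R$ of $A$.

Call a closed subset of $Y$ \emph{negligible} if its divisorial components have degree $0$. Removing such a set changes no degree, and we shall do so freely.

\begin{lemma}\label{der}
Let $g\in\K$. On a large model, outside a negligible set, $g'$ is regular wherever $g$ is. If $g'=0$, the poles of $g$ are negligible.
\end{lemma}

\begin{proof}
Take a model on which $(1:g)$ and $(1:g^2:g')$ are morphisms. The characteristic function of the second is at most $2T(g,r)+m(g'/g,r)+O(1)$, and $m(g'/g,r)=o(T_f(r))$. So the effective divisor $\max(2(g)_\infty,(g')_\infty)-2(g)_\infty$ has degree $0$. If $g'=0$, then $T(g,r)$ is bounded.
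\end{proof}

Thus a large model maps to $Z\subset J_k$ outside a negligible set. For a bundle $V$ and $j\leq k$, let $V^{[j]}$ be the bundle on $Y$ of sections of $\gamma^*V$ modulo $\tau^{j+1}$. The powers of $\tau$ filter it with $j+1$ quotients isomorphic to $V$.

A form $Q\in S_e\otimes\K$ has \emph{order} $j$ if $Q(\gamma(\tau))$ vanishes to order exactly $j$. The order of a subspace is the least order of its elements. Nonzero elements of $V_e\otimes\K$ have finite order, because the Wronskian of $V_e$ along $f$ is nonzero. A subspace of $V_e\otimes\K$ defines a subbundle of $V_e\otimes\OO_Y$ on large models, and its degree does not depend on the model.

The next lemma provides the auxiliary forms. Its point is that the order is exactly $j$.

\begin{lemma}\label{siegel}
Let $e<d$, $1\leq j\leq k$, $j<v_e$ and $h=je/(v_e-j)$. There is a subspace $A\subset V_e\otimes\K$ of order $j$ such that $\mu_{\min}(A)\geq -h$ on large models.
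\end{lemma}

\begin{proof}
The image of $V_e\otimes\OO_Y\to\OO(e)^{[j-1]}$ has rank at most $j$ and degree at most $je$. So the kernel has slope at least $-h$. Among the nonzero $\K$-subspaces of the kernel with slope $\geq -h$, choose $A$ of least dimension. Its nonzero subsheaves of smaller rank have slope $<-h$, so $\mu_{\min}(A)\geq -h$. The order $i$ of $A$ is at least $j$.

Suppose $i>j$. Let $A^+$ be spanned by $A$ and the forms $Q'$ obtained by differentiating the coefficients of the $Q\in A$. The map $Q\mapsto Q'$ from $A$ onto $A^+/A$ is $\K$-linear. It is regular outside a negligible set, by Lemma \ref{der} applied to the ratios of the Pl\"ucker coordinates of $A$. Hence $\mu_{\min}(A^+)\geq -h$.

Write $Q=\sum a_sQ_s$ in a basis of $V_e$, using affine coordinates. Differentiating the relations $\sum a_sQ_s(f)^{(r)}=0$ gives
\[
\sum a_s'\,Q_s(f)^{(r)}=-\sum a_s\,Q_s(f)^{(r+1)}\qquad (r<i).
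\]
So $A^+$ has order $i-1$. We repeat this until the order is $j$.
\end{proof}

For $1\leq j\leq k$ choose $e=e_j$ from the following table. Each entry is the last value of $j$ for which that $e$ is used.
\[
\begin{array}{l|cccccccccc}
e & 2&3&4&5&6&7&8&9&10&11\\ \hline
\text{Theorem \ref{A}} & 6&11&19&28&41&55&64\\
\text{Theorem \ref{B}} & 5&8&11&16&21&26&33&40&47&48
\end{array}
\]
With $h=je/(v_e-j)$ we then have
\begin{equation}\label{num}
1+h\leq\lambda,\qquad e+h-1\leq\lambda+\rho j,\qquad 2(e+h)\leq d .
\end{equation}
Since $h$ is convex in $j$, it suffices to check this at the ends of each interval.

Let $A_j$ be given by Lemma \ref{siegel}. For $j=0$ take $A_0=\OO_Y$ and $e=h=0$. Fix a model $Y$ large enough for all these bundles. Let $q_j:A_j\to\OO(e_j)$ be the nonzero map giving the coefficient of $\tau^j$. Put $B_j=A_j\otimes S_{d-e_j}$ and
\[
\mathcal N_j=\ker\big(B_j\oplus T_{\PP^4}\to\OO(d)\big),\qquad
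(Q\otimes G,\xi)\mapsto q_j(Q)\,G(\gamma(0))+dF(\xi).
\]
As $X_F$ is smooth, $\mathcal N_j$ is an extension of $B_j$ by $T_X$.

\begin{lemma}\label{piece}
Every coherent quotient $R$ of $\mathcal N_j$ satisfies $\deg R+\lambda\rk R\geq-\rho j$. If the image of $T_X$ in $R$ has rank $0$, then $\deg R+\lambda\rk R\geq 0$.
\end{lemma}

\begin{proof}
We drop the index $j$. In the second case $R$ modulo torsion is a quotient of $B$, and $\mu_{\min}(B)\geq -h\geq-\lambda$.

For the first assertion, let $M=\ker(S_{d-e}\otimes\OO\to\OO(d-e))$. The kernel of $\mathcal N\to T_{\PP^4}$ is an extension of $(\ker q)(d-e)$ by $A\otimes M$. The bundle $M(1)$ is globally generated, so $\mu_{\min}(A\otimes M)\geq-1-h$. Since $\deg q(A)\leq e$, a quotient of $\ker q$ of rank $r\geq1$ has degree at least $-h(r+1)-e\geq-(2h+e)r$. By (\ref{num}), the kernel of $\mathcal N\to T_{\PP^4}$ therefore has $\mu_{\min}\geq-\lambda$.

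It remains to treat quotients $R$ of the image $\mathcal T\subset T_{\PP^4}$. The sheaf
\[
T_{\PP^4}/\mathcal T\simeq\OO(d)/q(A)(d-e)
\]
is torsion of degree $e-\deg q(A)\leq e+h$, and $T_{\PP^4}(-1)$ is globally generated. If $R$ has rank $r\geq1$, it follows that $\deg R\geq r-e-h$. Hence $\deg R+\lambda r\geq1+\lambda-e-h\geq-\rho j$. A torsion quotient has nonnegative degree.
\end{proof}

We now assemble the vector fields. The pull-back of $T_{J_k}$ to $Y$ consists of the pairs $(G,\xi)\in (S_d\otimes\OO_Y)\oplus T_{\PP^4}^{[k]}$ with $G(\gamma)+dF_\gamma(\xi)=0$. Multiplication of forms maps each $B_j$ to $S_d\otimes\OO_Y$, and so maps
\[
\VV=\ker\Big(\bigoplus_{j=0}^kB_j\oplus T_{\PP^4}^{[k]}\longrightarrow\OO(d)^{[k]}\Big)
\]
to $T_{J_k}$. The sheaf $\VV$ contains $T_X^{[k]}$. Put $W^0=\VV$ and $W^j=\tau^jT_X^{[k]}$ for $j\geq1$. For a quotient $R$ of $\VV$, let $\operatorname{wt}R$ be the sum over $j\geq1$ of the ranks of the images of $W^j$.

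\begin{lemma}\label{slope}
Every coherent quotient $R$ of $\VV$ satisfies $\deg R+\rho\operatorname{wt}R\geq-\lambda\rk R$.
\end{lemma}

\begin{proof}
Filter $\VV$ by its intersections with $\bigoplus_{i\geq j}B_i\oplus\tau^jT_{\PP^4}^{[k]}$. The map $dF_\gamma$ sends $\tau^jT_{\PP^4}^{[k]}$ onto $\tau^j\OO(d)^{[k]}$, so the successive quotients are the $\mathcal N_j$. The induced filtration of $R$ has pieces $R_j$ that are quotients of the $\mathcal N_j$. Let $r_j$ be the rank of the image of $T_X$ in $R_j$. The image of $W^i$ in $R$ has rank at least $\sum_{j\geq i}r_j$, so $\operatorname{wt}R\geq\sum jr_j$. Now add the inequalities of Lemma \ref{piece}.
\end{proof}

\begin{proposition}\label{mult}
Every $P\in H^0(\XX,E_{k,m}(-t))$ vanishes along $Z$ to order at least $(t-\rho m)/\lambda$.
\end{proposition}

\begin{proof}
Assume $P\neq0$, and let $\mu$ be its order along $Z$. The Taylor term of order $\mu$ is a regular map $T_{J_k}^{\otimes\mu}|_Z\to\OO(-t)$. At the generic point it is nonzero, and it kills $T_Z$ in each argument. Since $Z$ dominates $U$, the spaces $T_Z$ and $T_X^{[k]}$ span $T_{J_k}$ there. We thus obtain a nonzero map
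\[
\Phi:\VV^{\otimes\mu}\to\OO(-t).
\]
In local coordinates, $W^j$ for $j\geq 1$ differentiates only with respect to jet variables of order $\geq j$. As $P$ has weight $m$, the map $\Phi$ kills $W^{j_1}\otimes\dots\otimes W^{j_\mu}$ whenever $\sum j_i>m$.

Extend the filtered sheaf $\VV$ to a torsion-free sheaf on all of $Y$. On $Y\times\PP^1$ use the movable class for which $L\boxtimes\OO(i)$ has degree $\deg L+\rho i$. Let $u$ be the coordinate on $\PP^1$. Let $\VV'$ be the sheaf equal to $\sum u^{-j}W^j$ near $u=0$, and to the pull-back of $\VV$ elsewhere.

By uniqueness, the Harder--Narasimhan filtration of $\VV'$ is invariant under rescaling of $u$. Generically it therefore comes from $Y$. Its last quotient corresponds to a quotient $R$ of $\VV$ and has degree $\deg R+\rho\operatorname{wt}R$. Lemma \ref{slope} gives $\mu_{\min}(\VV')\geq-\lambda$.

Outside a negligible set, $\Phi$ extends to a nonzero map $(\VV')^{\otimes\mu}\to\OO(-t)\boxtimes\OO(m)$. The tensor product theorem yields $-t+\rho m\geq-\lambda\mu$.
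\end{proof}

\section{Jet differentials}

We recall the filtration of \cite{GG}. In local coordinates on a smooth hypersurface $X$, write a jet as $z_i(\tau)=z_i(0)+\sum_{j=1}^k\xi_{ji}\tau^j$ for $i=1,2,3$. A monomial $\prod\xi_{ji}^{\nu_{ji}}$ has \emph{type} $l=(l_1,\dots,l_k)$, where $l_j=\sum_i\nu_{ji}$. Its weight is $m=\sum jl_j$ and its degree is $|l|=\sum l_j$.

Order the types of weight $m$ lexicographically by $(l_k,\dots,l_2)$. The \emph{symbol} of a polynomial is the sum of its terms of largest type. This defines a filtration of $E_{k,m}$ with graded pieces
\[
\Omega^{l}=S^{l_1}T_X^*\otimes\dots\otimes S^{l_k}T_X^* .
\]
To a monomial of weight $m$ we also attach the numbers
\[
p=\sum_j(\nu_{j1}+\nu_{j2}),\qquad w=\sum_j(j-1)\nu_{j3},\qquad c=\lambda p+\rho(m-w).
\]

Take $X=X_F$ with $F$ very generic. By base change, and because $U$ is affine, every section of every $E_{k,m}(-t)$ on $X$ extends to $\XX$. The generic jet of $Z$ has $\gamma'(0)\neq0$. By Lemma \ref{nondeg}(i), the image of $Z$ in $\XX$ has relative dimension at least $2$ over $U$. So there is an irreducible surface $\Sigma\subset X$ whose general point is the origin of a jet $\gamma\in Z$ with $\gamma'(0)\neq0$. Let $\Sigma$ be cut out by a form of degree $r$. Implied constants below may depend on $X$, $\Sigma$ and $k$.

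\begin{lemma}\label{symbol}
Let $x\in\Sigma$ be general. The symbols of type $l$ at $x$ of elements of $H^0(X,E_{k,m}(-t))$ span a space whose dimension is at most the number of monomials of type $l$ with $c\geq t$.
\end{lemma}

\begin{proof}
These symbols form a vector space together with $0$. So it suffices to show that each contains a monomial with $c\geq t$, in coordinates where the above jet is $\gamma(\tau)=(0,0,\tau)$.

Let $P$ be a section and put $\phi(\tau)=\tau+u_2\tau^2+\dots+u_k\tau^k$. The coefficient of $\prod u_j^{i_j}$ in $P(\,\cdot\circ\phi)$ is a global jet differential with the same twist and with weight $m-\sum(j-1)i_j$. We apply Proposition \ref{mult} to each of these coefficients. Write $\eta_i(\tau)=\sum_j\eta_{ji}\tau^j$ and
\[
\widetilde P(\eta,u)=P\big(\eta_1\circ\phi,\ \eta_2\circ\phi,\ \phi\big).
\]
If a monomial of $\widetilde P$ has degree $p$ in $\eta$ and exponents $i_j$ in $u$, then
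\begin{equation}\label{cost}
\lambda p+\rho\Big(m-\sum(j-1)i_j\Big)\geq t .
\end{equation}

The polynomial $\widetilde P$ is obtained from $P_x$ by substituting $\xi_{13}=1$, $\xi_{1i}=\eta_{1i}$ and, for $j\geq2$,
\[
\xi_{j3}=u_j,\qquad \xi_{ji}=\eta_{ji}+\eta_{1i}u_j+(\text{terms in variables of order}<j),
\]
where $i=1,2$. Among the monomials of the symbol of $P_x$, take those of least degree in $\xi_{11},\xi_{12}$. They occur in $\widetilde P$ with the same coefficients, after renaming the variables. By (\ref{cost}) they have $c\geq t$.
\end{proof}

The next bound is of Le Potier--Simpson type (cf.\ \cite[\S3.3]{HL}). Using the Gauss map makes it valid on an arbitrary surface $\Sigma$.

\begin{lemma}\label{surface}
Let $p_1\geq p_2\geq\dots$ be the values of $p$ on the monomials of type $l$, with multiplicity, and let $t\geq0$. If a subspace of $H^0(\Sigma,\Omega^l(-t))$ has generic rank $N$, its dimension is at most
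\[
\frac{rd}{2}\sum_{i=1}^N\Big(\frac{d-1}{2}\,p_i-|l|-t\Big)_+^2+O\big(N(|l|+1)\big).
\]
\end{lemma}

\begin{proof}
By the Euler and conormal sequences, $T_X^*(1)$ is the kernel of $\mathcal Q\to\OO(1)$, where $\mathcal Q$ is the cokernel of $dF:\OO(1-d)\to S_1\otimes\OO_X$. A general linear projection of the Gauss map gives a finite morphism $\pi:\Sigma\to\PP^2$ with $\pi^*\OO(1)=\OO(d-1)$. It also gives an exact sequence
\[
0\to\OO_\Sigma^{2}\to\mathcal Q|_\Sigma\to\pi^*\big(T_{\PP^2}(-1)\big)\to0 .
\]
At a general point, $\OO_\Sigma^2$ meets $T_X^*(1)$ in a line.

Filter $\bigotimes S^{l_j}\mathcal Q$ by the degree $p$ in the quotient. The graded pieces are $\pi^*\mathcal G_p$, where $\mathcal G_p$ is a sum of direct summands of $T_{\PP^2}(-1)^{\otimes p}$. Our space of sections inherits a filtration. Its $p$-th piece consists of sections of $(\pi^*\mathcal G_p)(-|l|-t)$. The generic rank $N(p)$ of this piece is at most the number of $i$ with $p_i=p$, and $\sum N(p)\leq N$.

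Pass to the normalization of $\Sigma$, and let $\mathcal W$ be the saturated subsheaf spanned by the $p$-th piece. The preimage $C$ of a general conic is a smooth irreducible curve of degree $2(d-1)rd$, along which $\mathcal W$ is a subbundle. On a smooth conic, $T_{\PP^2}(-1)$ is $\OO_{\PP^1}(1)^2$. Put $\beta=(d-1)p/2-|l|-t$. Then $\mathcal W(-iC)|_C$ embeds in a sum of line bundles of degree $(\beta-2(d-1)i)\deg C$, and by projection in a sum of $N(p)$ of them. Therefore
\begin{align*}
h^0(\mathcal W)&\leq N(p)\sum_{i\geq0}\big((\beta-2(d-1)i)\deg C+1\big)_+\\
&=N(p)\Big(\frac{rd}2\beta_+^2+O(|l|+1)\Big).
\end{align*}
Summing over $p$ gives the lemma.
\end{proof}

To use Riemann--Roch we also have to bound $h^2$.

\begin{lemma}\label{morse}
Let $v_1,\dots,v_k$ be independent uniformly distributed unit vectors in $\C^3$, and let $b_1\geq b_2\geq b_3$ be the eigenvalues of $\sum l_jv_jv_j^*$. Let $t\geq0$ and $s=(t+2|l|)/(d-1)$. Then $h^2(X,\Omega^l(-t))$ is at most
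\[
\frac d6\cdot\frac98(d-1)^3\,\E\big[b_1(s-b_2)_+(s-b_3)_+\big]\prod_j\frac{l_j^2}2+o\big((|l|+t)^{2k+3}\big).
\]
\end{lemma}

\begin{proof}
Let $\omega$ be the Fubini--Study form and $\mathrm{II}$ the second fundamental form of $X$. The form $\omega_G(\xi)=\|\mathrm{II}(\xi,\cdot)\|^2$ is closed, has class $(d-1)[\omega]$, and is positive definite almost everywhere. Give $\OO(-t)$ a metric with curvature $2|l|\omega-s\omega_G$.

The cohomology of $\Omega^l(-t)$ is that of $\OO(l_1,\dots,l_k)\otimes\OO(-t)$ on the $k$-fold fibre product of $\PP(T_X)$ over $X$. At $([v_1],\dots,[v_k])$ the curvature of this line bundle is the sum of the fibre forms and of a horizontal form $\Theta$. By the Gauss equation,
\[
\Theta(\xi)=\sum l_j|\mathrm{II}(\xi,v_j)|^2-s\,\omega_G(\xi)+\sum l_j\big(|\xi|^2-|\langle\xi,v_j\rangle|^2\big).
\]
Relative to $\omega_G$, the first term has eigenvalues $b_i$. The last term lies between $0$ and $|l|\omega$. Hence, where $\Theta$ has index $2$,
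\[
\Theta^3\leq(s-b_2)_+(s-b_3)_+\big((b_1-s)_+\,\omega_G^3+3|l|\,\omega\wedge\omega_G^2\big).
\]
The distribution of the $b_i$ is the same in every fibre. The last factor integrates over $X$ to $d(d-1)^3\big((b_1-s)_++3|l|/(d-1)\big)$. This is at most $\frac98d(d-1)^3b_1$, since $s\geq2|l|/(d-1)$, $|l|\leq3b_1$ and $d\geq25$.

The weak Morse inequality \cite{De85} states that, in dimension $N$, $h^2(L^{\otimes i})$ is at most $i^N/N!$ times the integral of $c_1(L)^N$ over the set of index $2$, up to $o(i^N)$. This proves the bound along each rational ray in $(l,t)$. The error is uniform. Indeed, the main term is continuous and homogeneous, and restriction to fixed very ample divisors shows that a unit change in $l_j$ or $t$ changes $h^2$ by $O((|l|+t)^{2k+2})$.
\end{proof}

Let $g_1,\dots,g_k$ be independent standard complex Gaussian vectors in $\C^3$. The $\varepsilon_{ji}=|g_{ji}|^2$ are independent exponential variables of mean $1$. From now on $b_1\geq b_2\geq b_3$ are the eigenvalues of $B=\sum g_jg_j^*/j$, whose diagonal entries are $x_i=\sum_j\varepsilon_{ji}/j$. For a constant $a>0$ put
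\[
y=x_1+x_2,\quad D=y+x_3,\quad \mathbf t=a+\rho\sum_{j,i}\varepsilon_{ji},\quad s=\frac{\mathbf t+2D}{d-1},
\]
\[
\beta=\frac{d-1}2\,y-D-\mathbf t,\qquad z=\lambda y-\rho\sum_j\Big(1-\frac1j\Big)\varepsilon_{j3}-a .
\]
With $H_i=\sum_{j=1}^kj^{-i}$, put $\chi=K_1^3+3K_1K_2+K_3$, where
\begin{align*}
K_1&=(d-5)H_1-3k\rho-a,\\
K_2&=-(d^2-5)H_2-2\rho(d-5)H_1+3k\rho^2,\\
K_3&=2\big((d^3-5)H_3+3\rho(d^2-5)H_2+3\rho^2(d-5)H_1-3k\rho^3\big).
\end{align*}
Finally let $\varphi(u,v)=u_+^3-(u-v_+)_+^3$.

\begin{proposition}\label{ineq}
Under $(*)$ there are random variables $\widetilde\beta$ and $\widetilde z$, distributed like $\beta$ and $z$ respectively, such that
\begin{equation}\label{main}
\chi\leq\frac98(d-1)^3\,\E\big[b_1(s-b_2)_+(s-b_3)_+\big]+\E\,\varphi(\widetilde\beta,\widetilde z).
\end{equation}
\end{proposition}

\begin{proof}
Let $M$ be large and $t_m=\lfloor aM+\rho m\rfloor$. Filter $H^0(X,E_{k,m}(-t_m))$ by the order of vanishing along $\Sigma$. The graded pieces are the restrictions to $\Sigma$ of the spaces $H^0(X,E_{k,m}(-t))$, for $t=t_m,t_m+r,\dots$ Filter each of these by type, and apply Lemmas \ref{symbol} and \ref{surface}. Let $c_1\geq c_2\geq\dots$ be the values of $c$ on the monomials of type $l$. Comparing the sum over $t$ with an integral, we get
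\begin{equation}\label{upper}
h^0(X,E_{k,m}(-t_m))\leq\frac d6\sum_l\sum_i\varphi\Big(\frac{d-1}2p_i-|l|-t_m,\ c_i-t_m\Big)
\end{equation}
up to an error $O((m+M)^2\rk E_{k,m})$. On the other hand,
\begin{equation}\label{lower}
h^0(X,E_{k,m}(-t_m))\geq\sum_l\big(\chi(X,\Omega^l(-t_m))-h^2(X,\Omega^l(-t_m))\big).
\end{equation}

Multiply both inequalities by $e^{-m/M}$, sum over $m$, and divide by
\[
\frac d6M^3\sum_me^{-m/M}\rk E_{k,m},
\]
which has order $M^{3k+3}$. In this way each monomial receives a probability proportional to $e^{-m/M}$. As $M\to\infty$, the variables $j\nu_{ji}/M$ converge in law to the $\varepsilon_{ji}$, with all moments bounded. The error terms tend to $0$.

In (\ref{upper}) the two arguments of $\varphi$, divided by $M$, converge separately in law to $\beta$ and $z$. Along a subsequence their joint law converges too, which gives the last term of (\ref{main}).

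The vector $g_j/|g_j|$ is uniform and independent of $|g_j|$. So Lemma \ref{morse} bounds the contribution of $h^2$ by the first term on the right of (\ref{main}).

Write the Chern roots of $T_X^*$ formally as $\alpha_ic_1(\OO(1))$. The first three power sums of the $\alpha_i$ are $d-5$, $5-d^2$ and $d^3-5$. By Riemann--Roch, the Euler characteristics in (\ref{lower}) contribute the third moment of $\sum_{j,i}\varepsilon_{ji}(\alpha_i/j-\rho)-a$. Its cumulants are $K_1,K_2,K_3$, so this moment is $\chi$.
\end{proof}

\section{Proof of the theorems}

Take $a=20$ for Theorem \ref{A} and $a=22$ for Theorem \ref{B}, and write $d=d_0+\delta$. We show that (\ref{main}) is false for all $\delta\geq0$. Every expectation needed will follow from
\begin{equation}\label{laplace}
\E\exp\Big(c_0+\sum c_{ji}\varepsilon_{ji}\Big)=e^{c_0}\prod(1-c_{ji})^{-1}\qquad(c_{ji}<1).
\end{equation}

Let $\Lambda=\alpha(\varepsilon_{11}+\varepsilon_{12})+\Lambda'$, where $\alpha>0$ and $\Lambda'$ is an affine function of the other $\varepsilon_{ji}$ with coefficients at most $\alpha$. The variables $y$, $z$ and $\beta$ have this form. Put
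\[
\sigma(\Lambda)=\frac{4\alpha}3,\qquad
\kappa(\Lambda)=\sigma(\Lambda)\log\Big(\tfrac14e^{-3/4}\,\E\,e^{\Lambda/\sigma(\Lambda)}\Big).
\]
Then $\sigma$ is additive, and $\kappa$ is subadditive by H\"older's inequality.

\begin{lemma}\label{tail}
Put $\sigma=\sigma(\beta)$ and $\sigma'=\sigma(\beta)-\sigma(z)$, and assume $\sigma'\geq0$. Let $u_0,\beta_0\geq0$ satisfy $\kappa(z)\leq-u_0\sigma(z)$ and $\kappa(\beta)+u_0\sigma\leq\beta_0$. Then
\[
\E\,\varphi(\widetilde\beta,\widetilde z)\leq R:=\sigma(z)e^{-u_0}\big(3\beta_0^2+6\beta_0(\sigma+\sigma')+6(\sigma^2+\sigma\sigma'+\sigma'^2)\big).
\]
\end{lemma}

\begin{proof}
For $u\geq 0$, the probability that $\varepsilon_{11}+\varepsilon_{12}\geq u$ is $(1+u)e^{-u}$. For every real $u$ it is thus at most $4e^{-3/4}e^{-3u/4}$. Conditioning on $\Lambda'$, we find that $\Lambda\geq\kappa(\Lambda)+u\sigma(\Lambda)$ has probability at most $e^{-u}$. Next,
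\[
\varphi(\widetilde\beta,\widetilde z)=\iint_{0<v<v'}6(v'-v)\,\mathbf 1_{\widetilde z>v}\,\mathbf 1_{\widetilde\beta>v'}\,dv\,dv' .
\]
Bound the probability of the joint event by the smaller of the two tail bounds. This gives
\[
\E\,\varphi(\widetilde\beta,\widetilde z)\leq e^{-u_0}\int_0^\infty\big((\beta_0+\sigma u)^3-(\beta_0+\sigma'u)^3\big)e^{-u}\,du=R .
\]
\end{proof}

\begin{lemma}\label{small}
Put $I=\E\big[(x_3+\frac12)^3e^{8s-4y}\big]$. Then
\[
\tfrac98\,\E\big[b_1(s-b_2)_+(s-b_3)_+\big]\leq I/13 .
\]
\end{lemma}

\begin{proof}
Since $b_2+b_3=D-b_1$,
\[
(s-b_2)_+(s-b_3)_+\leq\tfrac14(2s-D+b_1)_+^2\leq\frac{e^{4(2s-D+b_1)}}{16e^2}.
\]
Let $\Psi(x)=x^3e^{4x}$. For $x\geq0$ the function $\Psi''$ is increasing and at most $16(x+\frac12)^3e^{4x}$. For a uniform unit vector $v\in\C^3$, the squared modulus $u$ of its component along a top eigenvector of $B$ has density $2(1-u)$. Also $\langle Bv,v\rangle\geq b_1u$. Therefore
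\[
b_1e^{4b_1}=\int_0^1\Psi''(b_1u)(1-u)\,du\leq\tfrac12\,\E_v\Psi''(\langle Bv,v\rangle).
\]
The variables $s$ and $D$ are unitarily invariant, so in the total expectation we may replace $\langle Bv,v\rangle$ by $x_3$. It remains to note that $9/(16e^2)<1/13$.
\end{proof}

To compute $I$, write $8s-4y=c_0+\sum c_{ji}\varepsilon_{ji}$ and put $q_i=\sum_j(j(1-c_{j3}))^{-i}$. Then $I=I_1I_2$, where $I_1$ is the product (\ref{laplace}) and
\[
I_2=(q_1+\tfrac12)^3+3(q_1+\tfrac12)q_2+2q_3 .
\]
Evaluating these finite sums and products at $d=d_0$ gives the following values.
\[
\begin{array}{c|cc}
 & \text{Theorem \ref{A}} & \text{Theorem \ref{B}}\\ \hline
\sigma(z) & 10/3 & 4\\
\kappa(z) & <-5 & <-5.84\\
\sigma(\beta) & 91/6 & 343/18\\
\kappa(\beta) & <53.4 & <63.8\\
\kappa(y) & <9 & <9\\
u_0 & 1.5 & 1.46\\
\beta_0 & 76.15 & 91.63\\
R & <24600 & <45800\\
I_1 & <0.0016 & <0.001\\
I_2 & <870 & <500
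\end{array}
\]
In both cases $I/13<0.11$. Since $s$ decreases with $d$, the first term on the right of (\ref{main}) is at most $0.11(d-1)^3$ for every $d\geq d_0$.

Passing from $d_0$ to $d_0+\delta$ leaves $z$ unchanged and adds $\delta y/2$ to $\beta$. So $\sigma$ and $\sigma'$ increase by $2\delta/3$, and by subadditivity we may replace $\beta_0$ by $\beta_0+5.5\,\delta$. Each of these three numbers is multiplied by at most $1+\delta/13$. Hence $R$ is multiplied by at most $(1+\delta/13)^2$.

Finally we expand $\chi$. For Theorem \ref{A},
\begin{align*}
\chi&\geq29000+18700\,\delta+2400\,\delta^2+85\,\delta^3\\
&>24600(1+\delta/13)^2+0.11(25+\delta)^3 .
\end{align*}
For Theorem \ref{B},
\begin{align*}
\chi&\geq52000+25600\,\delta+2500\,\delta^2+69\,\delta^3\\
&>45800(1+\delta/13)^2+0.11(31+\delta)^3 .
\end{align*}
All these comparisons hold coefficient by coefficient. They contradict (\ref{main}), so $(*)$ is false.

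For $n=5$ this is Theorem \ref{A}. For $n=1$ it says that a generic hypersurface of degree $d\geq32$ contains no entire curve, and Theorem \ref{B} follows from Brody's theorem \cite{Br}.

\medskip

\begin{proof}[Proof of Corollary \ref{cor}]
Let $X$ be very generic of degree $d\geq26$, and suppose that it contains an entire curve. By Theorem \ref{A} and Ein's theorem, the Zariski closure of this curve is a curve or a surface of general type. The first case is impossible by uniformization. In the second, the curve lifts to a Zariski dense entire curve on a resolution. This contradicts \cite[Theorem 1.1]{GHX1}, which states that every entire curve on a smooth projective surface of general type lies in a rational or elliptic curve. Brody's theorem concludes the proof.
\end{proof}

\begin{thebibliography}{99}
\small
\bibitem{GVF} I. Ben Yaacov, P. Destic, E. Hrushovski, M. Szachniewicz, \emph{Globally valued fields: foundations}, preprint, 2024.
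\bibitem{BK} G. B\'erczi, F. Kirwan, \emph{Non-reductive geometric invariant theory and hyperbolicity}, Invent. Math. 235 (2024).
\bibitem{Br} R. Brody, \emph{Compact manifolds and hyperbolicity}, Trans. Amer. Math. Soc. 235 (1978).
\bibitem{Brot} D. Brotbek, \emph{On the hyperbolicity of general hypersurfaces}, Publ. Math. IH\'ES 126 (2017).
\bibitem{Cl} H. Clemens, \emph{Curves on generic hypersurfaces}, Ann. Sci. \'Ecole Norm. Sup. 19 (1986).
\bibitem{Dar} L. Darondeau, \emph{Slanted vector fields for jet spaces}, Math. Z. 282 (2016).
\bibitem{De85} J.-P. Demailly, \emph{Champs magn\'etiques et in\'egalit\'es de Morse pour la $d''$-cohomologie}, Ann. Inst. Fourier 35 (1985).
\bibitem{De11} J.-P. Demailly, \emph{Holomorphic Morse inequalities and the Green--Griffiths--Lang conjecture}, Pure Appl. Math. Q. 7 (2011).
\bibitem{DMR} S. Diverio, J. Merker, E. Rousseau, \emph{Effective algebraic degeneracy}, Invent. Math. 180 (2010).
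\bibitem{DT} S. Diverio, S. Trapani, \emph{A remark on the codimension of the Green--Griffiths locus of generic projective hypersurfaces of high degree}, J. Reine Angew. Math. 649 (2010).
\bibitem{Ein} L. Ein, \emph{Subvarieties of generic complete intersections}, Invent. Math. 94 (1988); II, Math. Ann. 289 (1991).
\bibitem{FW} G. Faltings, G. W\"ustholz, \emph{Diophantine approximations on projective spaces}, Invent. Math. 116 (1994).
\bibitem{GKP} D. Greb, S. Kebekus, T. Peternell, \emph{Movable curves and semistable sheaves}, Int. Math. Res. Not. (2016).
\bibitem{GG} M. Green, P. Griffiths, \emph{Two applications of algebraic geometry to entire holomorphic mappings}, The Chern Symposium 1979, Springer, 1980.
\bibitem{GHX1} B. Guo, L. Hou, S.-Y. Xie, \emph{Entire curves on surfaces of log general type}, arXiv:2612.24584.
\bibitem{GHX2} B. Guo, L. Hou, S.-Y. Xie, \emph{Kobayashi hyperbolicity conjecture}, arXiv:2612.13488.
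\bibitem{HL} D. Huybrechts, M. Lehn, \emph{The geometry of moduli spaces of sheaves}, 2nd ed., Cambridge Univ. Press, 2010.
\bibitem{Ko} S. Kobayashi, \emph{Hyperbolic manifolds and holomorphic mappings}, Marcel Dekker, 1970.
\bibitem{McQ} M. McQuillan, \emph{Diophantine approximations and foliations}, Publ. Math. IH\'ES 87 (1998).
\bibitem{Pa} M. P\u{a}un, \emph{Vector fields on the total space of hypersurfaces in the projective space and hyperbolicity}, Math. Ann. 340 (2008).
\bibitem{Ro} E. Rousseau, \emph{Weak analytic hyperbolicity of generic hypersurfaces of high degree in $\PP^4$}, Ann. Fac. Sci. Toulouse Math. 16 (2007); arXiv:math/0510285.
\bibitem{Siu} Y.-T. Siu, \emph{Hyperbolicity in complex geometry}, The legacy of Niels Henrik Abel, Springer, 2004.
\bibitem{Vo} C. Voisin, \emph{On a conjecture of Clemens on rational curves on hypersurfaces}, J. Differential Geom. 44 (1996); correction, 49 (1998).
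\end{thebibliography}

\end{document}
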